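\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{remq}[subsection]{Remark/Question}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Tup}{{\mathscr T}}
\newcommand{\FV}{{\rm FV}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Gaps in joint isoperimetric spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

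\begin{abstract}
We show that Gromov's isoperimetric gap occurs in every dimension, with a
width determined by the dimensions below. If a group has filling exponents
$\alpha_1,\dots,\alpha_k$ over a finite ring, then either $\alpha_k=1$ or
$\alpha_k\geq 1+1/(\alpha_1\cdots\alpha_{k-1})$. Over the integers, an
exponent below this threshold forces every $k$-cycle to have a filling of
polylogarithmic depth and almost linear support. The same gap follows for
Dehn functions with embedded representatives. Free abelian and Heisenberg
groups attain the threshold.
\end{abstract}

\maketitle

\section{Introduction}

The Dehn function $\delta(x)$ of a finitely presented group records how much
area is needed to fill loops of length $x$. The basic restriction on these
functions is Gromov's gap: if $\delta(x)=o(x^2)$ then $\delta$ is linear
\cite{Gr87}. (See \cite{Bow} for a short proof, and \cite{BKV} for
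homological versions.) Among power functions there is no other gap, since the
exponents that occur are dense in $[2,\infty)$ \cite{BB}.

Filling $k$-spheres by balls gives the $k$-dimensional Dehn function
$\delta^{(k)}(x)$ \cite{AWP}. The numbers $\alpha$ for which $x^\alpha$ is
equivalent to such a function form the $k$-dimensional isoperimetric spectrum.
Brady, Bridson, Forester and Shankar \cite{BBFS} showed that this set is dense
in $[1+\frac1k,\infty)$. Brady and Forester \cite{BF} then showed that for
$k\geq2$ it is dense in all of $[1,\infty)$. Taken one dimension at a time,
the higher spectra have no gaps.

In nonpositive curvature the picture is different. Gromov \cite{Gr93}
conjectured that in a cocompact CAT(0) space the filling exponent of
$k$-cycles drops from the Euclidean value $1+\frac1k$ directly to $1$ when $k$
reaches the rank. Wenger \cite{Wen} proved that fillings become sub-Euclidean
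there, and exponents arbitrarily close to $1$ were obtained in rank two in
\cite{DLPS,LSU}. Peteranderl \cite{Pet} proved that a sub-Euclidean inequality
improves to a linear one in CAT(0) spaces of finite asymptotic Nagata
dimension. The cocompact case is treated in the recent preprint \cite{Coc},
while Stadler \cite{Sta} has shown that linearity can fail in general CAT(0)
spaces. In all of these spaces, cycles of every lower dimension have Euclidean
fillings.

This suggests studying the \emph{joint} spectrum: which sequences of exponents
$(\alpha_1,\dots,\alpha_k)$ can belong to a single group? We show that
polynomial inequalities of any degree below dimension $k$ produce a gap in
dimension $k$. No curvature or coning hypothesis is needed.

Let $R$ be $\Z$ or a finite ring. We write $\FV^{(j)}_R(x)$ for the
homological Dehn function that measures fillings of $j$-cycles with
coefficients in $R$; the definition is recalled in Section \ref{prelim}. Given
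numbers $\alpha_1,\dots,\alpha_{k-1}\geq1$, we put
\[ w \ = \ \alpha_1\alpha_2\cdots\alpha_{k-1}, \]
with $w=1$ when $k=1$. We begin with finite coefficients.

\begin{theorem}\label{finitethm}
Let $G$ be a group of type $\mathcal F_{k+1}$ and let $R$ be a finite ring.
Suppose that $\FV^{(j)}_R(x)\preceq x^{\alpha_j}$ for all $j<k$, or that
$\FV^{(j)}_\Z(x)\preceq x^{\alpha_j}$ for all $j<k$.
\begin{itemize}
\item[(a)] If $\FV^{(k)}_R(x)\preceq x^\alpha$ for some $\alpha<1+1/w$, then
$\FV^{(k)}_R(x)\preceq x(\log x)^C$ for some $C$.
\item[(b)] If $\FV^{(k)}_R(x)=o(x^{1+1/w})$ and $G$ has finite Assouad--Nagata
dimension, then $\FV^{(k)}_R(x)$ is linear.
\end{itemize}
\end{theorem}

For $k=1$ the threshold $1+1/w$ is Gromov's exponent $2$. When the lower
fillings are Euclidean we have $w=k$, and it is the Euclidean exponent
$1+\frac1k$. The theorem constrains the joint spectrum as follows.

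\begin{corollary}\label{jointcor}
Let $G$ be of type $\mathcal F_{n+1}$ and let $R$ be a finite ring. Suppose
that $\FV^{(j)}_R(x)\simeq x^{\alpha_j}$, with $\alpha_j\geq1$, for
$j=1,\dots,n$. Then there is an index $\nu\leq n+1$ such that
\[ \alpha_k \ \geq \ 1+\frac{1}{\alpha_1\cdots\alpha_{k-1}}
\quad\text{for } k<\nu, \qquad\qquad
\alpha_k=1 \quad\text{for } \nu\leq k\leq n. \]
\end{corollary}

Thus the products $\alpha_1\cdots\alpha_k$ increase by at least $1$ at each
step until they become constant. The index $\nu$ plays the part of the rank.

Over the integers a chain may cover a cell many times, and the problem is
harder. We obtain the following, for the same threshold. Here $X$ is a
$k$-connected simplicial complex on which $G$ acts freely and cocompactly.

\begin{theorem}\label{intthm}
Let $G$ be of type $\mathcal F_{k+1}$, with
$\FV^{(j)}_\Z(x)\preceq x^{\alpha_j}$ for $j=1,\dots,k$, and suppose that
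$\alpha_k<1+1/w$. Then there is a constant $C$ such that every integral
$k$-cycle $z$ of volume $x\geq2$ in $X$ bounds an integral chain which
\begin{itemize}
\item[(i)] lies within distance $C(\log x)^C$ of $z$,
\item[(ii)] involves at most $Cx(\log x)^C$ distinct cells, and
\item[(iii)] has volume at most $Cx^C$.
\end{itemize}
\end{theorem}

The Dehn functions computed in \cite{BBFS} and \cite{BF} have \emph{embedded
representatives}: their lower bounds come from embedded balls in a
contractible $(k+1)$-complex. For such functions Theorem \ref{intthm} gives
the gap itself.

\begin{corollary}\label{dehncor}
Let $G$ be of type $\mathcal F_{k+1}$, with
$\delta^{(j)}(x)\preceq x^{\alpha_j}$ for $j\leq k$. If $k\geq 2$, assume the
bound for $j=2$ also for the strong Dehn function $\Delta^{(2)}(x)$. If
$\delta^{(k)}(x)\simeq x^{\alpha_k}$ has embedded representatives, then
$\alpha_k=1$ or $\alpha_k\geq1+1/w$.
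\end{corollary}

In particular, examples of this kind with two-dimensional exponents decreasing
to $1$, such as those of \cite{BF}, cannot have their ordinary Dehn functions
bounded by polynomials of a fixed degree.

The threshold cannot be raised. It is attained by $\Z^{k+1}$, where $w=k$, and
for even $k$ by the Heisenberg group of dimension $k+1$, where $w=k+1$. In fact
the proofs use only that a $k$-simplex of diameter $r$ can be spanned with
volume $O(r^w)$. In that form the threshold is attained by every lattice in a
Carnot group of dimension $k+1$ (Section \ref{lowersec}).

\subsection*{Methods}
Following Peteranderl \cite{Pet}, we approximate a least-volume filling by
large simplices of a single size $s$, and then fill each simplex afresh. In
\cite{Pet} the simplices are counted by the Federer--Fleming theorem, and
there is about one for every $s^{k+1}$ units of volume. A new simplex costs
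$s^{w\alpha}$, so this count yields nothing once $w\geq k+1$.

We count \emph{distinct} simplices instead. By an argument going back to
Gromov \cite{Gr83} (see also \cite{AK}), a least-volume filling has volume
at least a constant times $s^Q$ in its interior balls of radius $s$, where
$Q=\alpha/(\alpha-1)$. Up to logarithms, there is then one distinct simplex
for every $s^Q$ units of volume. The inequality $w\alpha<Q$ is exactly
$\alpha<1+1/w$, and over a finite ring this completes the proof.

Over $\Z$ the few simplices come with large multiplicities. The main new step
is Proposition \ref{removal}. It shows that an integral combination of small
chains can be cleared out of the region where those chains are sparse, almost
regardless of its coefficients. We rebuild the combination one binary digit at
a time, and apply the isoperimetric inequality after each doubling. Division
by two is also used, for a different purpose, in Young's work on filling
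multiples of a cycle \cite{Y3}. Alternating this step with approximation by
large simplices reduces the number of distinct simplices until only those near
the boundary remain.

\begin{remq}
Theorem \ref{intthm} bounds the multiplicities in the filling only by a
polynomial. We therefore do not prove that $\FV^{(k)}_\Z$ is almost linear
under its hypotheses, and we do not know whether Corollary \ref{dehncor} holds
without embedded representatives. We also do not know whether the logarithm in
Theorem \ref{finitethm}(a) is needed for some group.
\end{remq}

\section{Preliminaries}\label{prelim}

We fix notation, and then record some elementary facts about least-volume
fillings and about cutting a chain into pieces.

\subsection*{Chains and volume}
Throughout, $X$ is a connected simplicial complex of finite dimension, and its
simplices are called \emph{cells}. Give the set of cells the path metric $d$
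in which two distinct cells are at distance one when they intersect. On
vertices, $d$ exceeds the edge-path distance by at most one. Closed balls and
neighborhoods are written $B(\sigma,t)$ and $N_t(W)$.

The ring $R$ is either $\Z$ or a nonzero finite commutative ring. The
\emph{support} $\supp T$ of a chain $T$ is the set of cells with nonzero
coefficient. The \emph{volume} $\abs T$ is the sum of the absolute values of
the coefficients if $R=\Z$, and is the cardinality $\#\supp T$ if $R$ is
finite. For a set of cells $W$, let $T\cap W$ and $T\setminus W$ be the parts
of $T$ inside and outside $W$.

Put $\kappa=2(\dim X+1)$, so that $\abs{\partial T}\leq\kappa\abs T$. The
letters $C$ and $\epsilon$ denote large and small positive constants, which
may change from line to line. They depend only on $X$ and on the isoperimetric
inequalities assumed for it.

\subsection*{Filling functions}
A \emph{filling} of a cycle $z$ is a chain $T$ with $\partial T=z$. If $X$ is
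$j$-connected, $\FV^{(j)}_R(x)$ is the supremum, over $j$-cycles of volume at
most $x$, of the least volume of a filling. We index by the dimension of the
cycle. Write $f\preceq g$ if $f(x)\leq Cg(Cx+C)+Cx+C$, and $f\simeq g$ if also
$g\preceq f$.

A group $G$ of type $\mathcal F_{j+1}$ acts freely and cocompactly on a
$j$-connected simplicial complex, and up to $\simeq$ the function
$\FV^{(j)}_R$ depends only on $G$; see \cite{LM,Weis}. For $\alpha\geq1$, the
relation $\FV^{(j)}_R(x)\preceq x^\alpha$ says that
$\FV^{(j)}_R(x)\leq C_0x^\alpha$ for all $x$, with some $C_0\geq1$.

The strong Dehn function $\Delta^{(2)}$ of \cite{BF} bounds the volume needed
to extend a map of the boundary of an arbitrary compact $3$-manifold over that
manifold. We will use the following standard comparison.

\begin{lemma}\label{compare}
Let $\alpha\geq1$. If $j\neq2$ and $\delta^{(j)}(x)\preceq x^\alpha$, or if
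$j=2$ and $\Delta^{(2)}(x)\preceq x^\alpha$, then
$\FV^{(j)}_\Z(x)\preceq x^\alpha$.
\end{lemma}

\begin{proof}
A $1$-cycle is a sum of loops of the same total length, and $x^\alpha$ is
superadditive. A $2$-cycle is carried by a closed oriented surface of the same
area, which bounds a union of handlebodies. For $j\geq3$ the two functions are
equivalent by the Hurewicz theorem; see \cite{ABDY}.
\end{proof}

\subsection*{Least-volume fillings}
Volumes are integers, so least-volume fillings exist. Any part $T\cap W$ of
such a filling is a least-volume filling of its own boundary.

\begin{lemma}\label{density}
Let $T$ be a least-volume filling of a $j$-cycle $z$.
\begin{itemize}
\item[(a)] $\supp T\subset N_{\abs T}(\supp z)$.
\item[(b)] Suppose that $\FV^{(j)}_R(x)\leq C_0x^\alpha$. Let $s\geq1$ be an
integer and let $\sigma\in\supp T$ satisfy $d(\sigma,\supp z)>s+1$. Then
$\abs{T\cap B(\sigma,s)}$ is at least $\epsilon s^{Q}$ if $\alpha>1$, where
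$Q=\alpha/(\alpha-1)$, and at least $(1+\epsilon)^s$ if $\alpha=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $\supp T$ into components under the relation of intersection. The
corresponding parts of $T$ have boundaries with disjoint supports. None of
these boundaries is zero, by minimality. So each component has a face in
$\supp z$, which gives (a).

For (b), write $B_t=B(\sigma,t)$ and $v(t)=\abs{T\cap B_t}$, and let
$1\leq t\leq s$. A cell $\tau$ of $\partial(T\cap B_t)$ is not in $\supp z$,
so it is a face of a cell outside $B_t$. Hence it is not a face of any cell in
$B_{t-1}$. Therefore $\abs{\partial(T\cap B_t)}\leq\kappa(v(t)-v(t-1))$, and
minimality gives
\[ v(t)-v(t-1) \ \geq \ \epsilon\, v(t)^{1/\alpha}. \]
If $\alpha=1$ the claim follows, since $v(0)\geq1$. If $\alpha>1$ then
$1/Q=1-1/\alpha$, and by concavity
\[ v(t)^{1/Q}-v(t-1)^{1/Q} \ \geq \
Q^{-1}v(t)^{-1/\alpha}\bigl(v(t)-v(t-1)\bigr) \ \geq \ \epsilon/Q. \]
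Now sum over $t$.
\end{proof}

\subsection*{Two decompositions}
Both of the next lemmas use the ball-growing method of Awerbuch and Peleg
\cite{AP}.

\begin{lemma}\label{cutting}
Let $\ell\geq\Lambda\geq1$ be integers and let $T$ be a chain with
$\abs T\leq2^\Lambda$. Then $T$ is a sum of chains $T_i$ with disjoint
supports, each contained in a ball $B(\sigma_i,\ell)$, such that for every set
of cells $L$,
\[ \sum_i\abs{\partial T_i\setminus L} \ \leq \
\abs{\partial T\setminus L}+\kappa\Lambda\abs T/\ell. \]
\end{lemma}

\begin{proof}
Suppose that $T_1,\dots,T_{i-1}$ have been removed from $T$, leaving
$T'\neq0$. Choose $\sigma_i\in\supp T'$ and put
$v(t)=\abs{T'\cap B(\sigma_i,t)}$. Since $(1+\Lambda/\ell)^\ell\geq2^\Lambda$,
there is an integer $0\leq t<\ell$ with $v(t+1)\leq(1+\Lambda/\ell)v(t)$. Let
$T_i=T'\cap B(\sigma_i,t)$, and call the cells of $T'$ at distance $t+1$ from
$\sigma_i$ \emph{rim cells}. Over all stages, the rim cells carry volume at
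most $\Lambda\abs T/\ell$.

Let $\tau$ be a codimension-one face of a cell of $T$, and let $T_i$ be the
first piece having a cell that contains $\tau$. Every cell of a later piece
that contains $\tau$ is a rim cell. Hence the contribution of $\tau$ to
$\sum_i\abs{\partial T_i}$ exceeds its contribution to $\abs{\partial T}$ by
at most twice the volume of the rim cells containing $\tau$. Sum over
$\tau\notin L$.
\end{proof}

Let $Y$ be a set of vertices. A map $\pi\colon Y\to X^{(0)}$ is
\emph{$(s,\rho,\lambda)$-sparse} if it moves each point by at most $\rho$, and
takes each subset of diameter at most $s$ to at most $\lambda$ points.

\begin{lemma}\label{sparse}
Let $\Lambda\geq1$ be an integer and suppose that $\#Y\leq2^\Lambda$. Then for
every $s\geq1$ there is an $(s,s\Lambda,\Lambda+1)$-sparse map on $Y$.
\end{lemma}

\begin{proof}
We work in rounds. At the start of a round, let $Z$ be the set of points where
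$\pi$ is still undefined. Choose $y\in Z$ and an integer $0\leq t\leq\Lambda$
such that
\[ \#\bigl(Z\cap B(y,(t+1)s)\bigr) \ \leq \ 2\,\#\bigl(Z\cap B(y,ts)\bigr). \]
Let $\pi$ send the cluster $Z\cap B(y,ts)$ to $y$, and delete all of
$B(y,(t+1)s)$ from $Z$. Repeat until $Z$ is empty. The clusters formed in one
round are more than $s$ apart, and they contain at least half of the points
present at its start. So there are at most $\Lambda+1$ rounds, and a set of
diameter at most $s$ meets at most one cluster from each.
\end{proof}

The group $G$ has \emph{finite Assouad--Nagata dimension} if there is a
constant $\lambda$ with the following property. For each $s\geq1$, the group
can be partitioned into sets of diameter at most $\lambda s$, so that every
set of diameter at most $s$ meets at most $\lambda$ of them. This is a
quasi-isometry invariant. It provides $(s,Cs,C)$-sparse maps on the whole
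vertex set of a model for $G$.

\section{The model space and its simplices}\label{modelsec}

\subsection*{Spanning systems}
Let $G$ be of type $\mathcal F_{k+1}$, acting freely and cocompactly on the
$k$-connected complex $X$. After a barycentric subdivision, we may order the
vertices of each cell equivariantly and compatibly with faces.

A \emph{tuple} of dimension $j$ is a sequence $(v_0,\dots,v_j)$ of vertices of
$X$, with repetitions allowed. Let $\Tup_j$ be the free $R$-module on these,
with the usual boundary operator. Listing the vertices of a cell in order
defines a chain map $P\colon C_*(X;R)\to\Tup_*$.

\begin{definition}
A \emph{spanning system of exponent $w\geq1$} is a chain map
$\iota\colon\Tup_j\to C_j(X;R)$, defined for $j\leq k$, with the following
properties. First, $\iota P=\id$. Second, there are constants $C,D$ such that
\[ \abs{\iota\tau} \ \leq \ Cr^w, \qquad
\supp\iota\tau \ \subset \ N_{Cr^D}(\tau) \]
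for every $r\geq1$ and every tuple $\tau$ of diameter at most $r$.
\end{definition}

\begin{lemma}\label{spanning}
If $\FV^{(j)}(x)\preceq x^{\alpha_j}$ for all $j<k$, over $R$ or over $\Z$,
then there is a spanning system over $R$ of exponent
$w=\alpha_1\cdots\alpha_{k-1}$.
\end{lemma}

\begin{proof}
If $\tau=P\sigma$ for a cell $\sigma$, put $\iota\tau=\sigma$. Send every
other $1$-dimensional tuple to a geodesic edge path. For the remaining tuples
of dimension $j=2,\dots,k$, let $\iota\tau$ be a least-volume filling of
$\iota\partial\tau$. By induction its volume is at most
$Cr^{\alpha_1\cdots\alpha_{j-1}}$, and Lemma \ref{density}(a) bounds its
distance from $\tau$. An integral spanning system gives one over $R$ by
reducing coefficients.
\end{proof}

Suppose now that $\FV^{(k)}_R$ is polynomially bounded. We extend a spanning
system to dimension $k+1$ by letting $\iota\tau$ be a least-volume filling of
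$\iota\partial\tau$. After increasing $C$ and $D$, every $(k+1)$-dimensional
tuple of diameter at most $r$ satisfies
\begin{equation}\label{topsimplex}
\abs{\partial\iota\tau}\leq Cr^w, \qquad
\abs{\iota\tau}\leq\FV^{(k)}_R(Cr^w), \qquad
\supp\iota\tau\subset N_{Cr^D}(\tau).
\end{equation}
The chain $\iota\tau$ may reach much farther than $r$ from its vertices. The
arguments below allow for this.

\subsection*{Coarsening a filling}
The volume of an element of $\Tup_j$ is defined as for chains, using the basis
of tuples.

\begin{lemma}\label{coarsen}
Let $T$ be a filling of a $k$-cycle $z$, and let $s,\rho\geq1$. Let $\pi$ be a
$(2s+2,\rho,\lambda)$-sparse map on the vertices of the cells of $T$.
\begin{itemize}
\item[(a)] There is $\gamma\in\Tup_{k+1}$ with $\abs\gamma\leq(k+1)\abs z$
such that $\iota\pi_*PT-\iota\gamma$ is a filling of $z$. The tuples in
$\pi_*PT$ and in $\gamma$ have diameter at most $4\rho$, and the vertices of
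$\gamma$ lie within $\rho+1$ of $\supp z$.
\item[(b)] If a part $T'$ of $T$ is covered by $n$ balls of radius $s$, then
$\pi_*PT'$ involves at most $\lambda^{k+2}n$ distinct tuples.
\end{itemize}
\end{lemma}

\begin{proof}
The prism operator
\[ \Pi(v_0,\dots,v_j) \ = \ \sum_{i=0}^j(-1)^i
(v_0,\dots,v_i,\pi v_i,\dots,\pi v_j) \]
satisfies $\partial\Pi+\Pi\partial=\pi_*-\id$. Put $\gamma=\Pi Pz$. Then
$\partial(\pi_*PT-\gamma)=Pz$, and applying $\iota$ gives (a). For (b), the
vertices of the cells in a ball of radius $s$ form a set of diameter at most
$2s+2$. They have at most $\lambda$ images, from which at most $\lambda^{k+2}$
tuples can be formed.
\end{proof}

\section{The upper bound}\label{uppersec}

In this section we prove Theorems \ref{finitethm} and \ref{intthm}. The only
assumption made below dimension $k$ is that $X$ has a spanning system of
exponent $w$; this suffices by Lemma \ref{spanning}. We abbreviate
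$\FV^{(k)}_R$ to $\FV$, and assume that $\FV(x)\leq C_0x^\alpha$. Increasing
$\alpha$ slightly if necessary, we take $\alpha>1$, and we put
$Q=\alpha/(\alpha-1)$. Note that
\begin{equation}\label{threshold}
\alpha<1+1/w \quad\Longleftrightarrow\quad w\alpha<w+1<Q.
\end{equation}

\subsection*{The finite case}
Here $R$ is finite. For part (b) of Theorem \ref{finitethm} we take
$\alpha=1+1/w$, so that $Q=w+1$.

Let $z$ be a $k$-cycle of volume $x\geq2$, let $T$ be a least-volume filling,
and put $V=\abs T$. Fix an integer $s\geq1$. The cells of $T$ within $s+1$ of
$\supp z$ are covered by $x$ balls of radius $2s$. Among the other cells of
$T$, choose a maximal family with pairwise distances greater than $2s$. The
balls of radius $s$ about them are disjoint, and by Lemma \ref{density}(b)
each contains at least $\epsilon s^Q$ cells of $T$. So $\supp T$ is covered by
at most $x+CVs^{-Q}$ balls of radius $2s$.

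Let $\pi$ be a $(6s,\rho,\lambda)$-sparse map on the vertices of $T$, and
consider the filling of $z$ given by Lemma \ref{coarsen}. Multiplying a chain
by an element of $R$ does not increase its volume, so each distinct tuple is
paid for only once. By \eqref{topsimplex} and the minimality of $T$,
\begin{equation}\label{absorb}
V \ \leq \ \Bigl(\lambda^{k+2}\bigl(x+CVs^{-Q}\bigr)+(k+1)x\Bigr)\,
\FV(C\rho^w).
\end{equation}

\begin{proof}[Proof of Theorem \ref{finitethm}]
For (a), the number of vertices of $T$ is at most $2^\Lambda$ for some integer
$2\leq\Lambda\leq C\log x$. By Lemma \ref{sparse} we may take
$\lambda=\Lambda+1$ and $\rho=6s\Lambda$. The coefficient of $V$ on the right
of \eqref{absorb} is then at most
\[ C\Lambda^{k+2+w\alpha}\,s^{w\alpha-Q}. \]
By \eqref{threshold}, this is at most $1/2$ when $s$ is a sufficiently large
fixed power of $\Lambda$. With that choice \eqref{absorb} gives
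$V\leq x\Lambda^C$.

For (b), we may take $\lambda\leq C$ and $\rho\leq Cs$. The coefficient of $V$
is at most $Cs^{-w-1}\FV(Cs^w)$, which tends to zero as $s\to\infty$. Choose
$s$, independently of $z$, so that it is at most $1/2$. Then $V\leq Cx$.
\end{proof}

\begin{remark}
The finiteness of $R$ was not used, only the fact that volume counts cells. So
Theorem \ref{finitethm} also holds for the discrete filling functions of
\cite{BKV,Weis}, over any commutative ring.
\end{remark}

\subsection*{The integral case}
From now on $R=\Z$ and $\alpha<1+1/w$. Let $\ell\geq\Lambda\geq1$ be integers,
to be chosen later. The first lemma shrinks a chain at the cost of setting
part of it aside. That part lies near a prescribed set $L$, or in a small
number of balls.

\begin{lemma}\label{step}
Let $L$ be a set of cells and let $U$ be a $(k+1)$-chain. Suppose that
\[ \abs U\leq M\leq2^\Lambda \qquad\text{and}\qquad
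\abs{\partial U\setminus L}\leq M/\ell. \]
Then there are chains $U^\flat$, $U^\sharp$ with
$\partial U=\partial U^\flat+\partial U^\sharp$, and a set of cells $H$, such
that:
\begin{itemize}
\item[(a)] $\abs{U^\flat}\leq M/4$ and
$\supp U^\flat\subset N_{2\ell^Q}(\supp U)$;
\item[(b)] $U^\sharp$ is a part of $U$, and both $U^\sharp$ and
$\partial U^\sharp$ are supported in $N_{4\ell}(L\cup H)$;
\item[(c)] $\#H\leq C\Lambda^Q\ell^{-Q}M$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $U=\sum U_i$ as in Lemma \ref{cutting}, so that
\begin{equation}\label{walls}
\sum_i\abs{\partial U_i\setminus L} \ \leq \ 2\kappa\Lambda M/\ell.
\end{equation}
Put $\theta=\bigl(\ell/(8\kappa C_0\Lambda)\bigr)^{Q-1}$. Since
$(Q-1)(\alpha-1)=1$, we have $C_0\theta^{\alpha-1}=\ell/(8\kappa\Lambda)$.
Among the pieces whose boundary has no cell in $L$, call $U_i$ \emph{light} if
$\abs{\partial U_i}\leq\theta$ and \emph{heavy} otherwise.

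Let $U^\flat$ be the sum of least-volume fillings of the cycles
$\partial U_i$, over the light pieces. Each of these fillings has volume at
most
\[ C_0\abs{\partial U_i}^\alpha \ \leq \
\frac{\ell}{8\kappa\Lambda}\abs{\partial U_i} \ \leq \ \ell^Q. \]
Now (a) follows from \eqref{walls} and Lemma \ref{density}(a).

Let $U^\sharp$ be the sum of all the pieces that are not light, and let $H$
consist of the centers $\sigma_i$ of the heavy pieces. Every piece of
$U^\sharp$ has its center within $\ell+1$ of $L\cup H$, which gives (b). By
\eqref{walls} there are at most $2\kappa\Lambda M/(\ell\theta)$ heavy pieces,
which gives (c).
\end{proof}

Next we treat chains with large coefficients. The point of the following
proposition is that the bound on $\#H$ involves the number $n$ of chains, and
involves their coefficients only through $\Lambda$.

\begin{proposition}\label{removal}
Let $b\geq1$, and let $A_1,\dots,A_n$ be $(k+1)$-chains with
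$\abs{A_a}\leq b$ and $\abs{\partial A_a}\leq b/\ell$. Let
$T=\sum_am_aA_a$ with $m_a\in\Z$, put $m=\sum_a\abs{m_a}$, and suppose that
$2bm\leq2^\Lambda$. Let $L=\supp\partial T$. Then there are a filling $E$ of
$\partial T$ and a set of cells $H$ such that:
\begin{itemize}
\item[(a)] $\supp E\subset N_{8\Lambda\ell}(L\cup H)$ and
$\#H\leq C\Lambda^{Q+1}\ell^{-Q}\,bn$;
\item[(b)] $\abs E\leq3\Lambda bm$;
\item[(c)] $\supp E$ lies within $4\Lambda\ell^Q$ of $\bigcup_a\supp A_a$.
\end{itemize}
\end{proposition}

\begin{proof}
Changing signs and discarding terms, assume that $m_a\geq1$ for all $a$. For
$0\leq j\leq\Lambda$ define
\[ T_j \ = \ \sum_a\lfloor2^{-j}m_a\rfloor A_a, \qquad
M_j \ = \ 2b\sum_a\min\{1,2^{-j}m_a\}. \]
Then $T_0=T$ and $T_\Lambda=0$. Also $M_{j+1}\leq M_j\leq2bn\leq2^\Lambda$ and
$2^jM_j\leq2bm$.

The coefficient of $A_a$ in $T_j-2T_{j+1}$ is a binary digit of $m_a$, and it
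vanishes when $m_a<2^j$. Therefore
\begin{equation}\label{digit}
\abs{T_j-2T_{j+1}} \ \leq \ M_j/2.
\end{equation}
Writing $\{t\}$ for the fractional part of $t$, we have an identity of
rational chains
\[ \partial T_j \ = \ 2^{-j}\partial T-\sum_a\{2^{-j}m_a\}\,\partial A_a. \]
The first term is supported in $L$, and $\{t\}\leq\min\{1,t\}$. Therefore
\begin{equation}\label{error}
\abs{\partial T_j\setminus L} \ \leq \ M_j/\ell.
\end{equation}
For $j<0$ put $T_j=T$ and $M_j=4^jM_0$.

By downward induction, for $j=\Lambda,\dots,-\Lambda$, we construct chains
$F_j,E_j$ and sets $L_j\supset L$ such that
\begin{equation}\label{invariant}
\partial F_j+\partial E_j=\partial T_j, \qquad \abs{F_j}\leq M_j/4, \qquad
\supp E_j\cup\supp\partial E_j\subset L_j.
\end{equation}
Start with $F_\Lambda=E_\Lambda=0$ and $L_\Lambda=L$.

If $0\leq j<\Lambda$, let $U_j=2F_{j+1}+(T_j-2T_{j+1})$. By \eqref{digit} we
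have $\abs{U_j}\leq M_{j+1}/2+M_j/2\leq M_j$. Moreover
$\partial U_j=\partial T_j-2\partial E_{j+1}$, so
$\abs{\partial U_j\setminus L_{j+1}}\leq M_j/\ell$ by \eqref{error}. Apply
Lemma \ref{step} to $U_j$, $L_{j+1}$ and $M_j$, obtaining a set $H_j$, and put
\[ F_j=U_j^\flat, \qquad E_j=2E_{j+1}+U_j^\sharp, \qquad
L_j=N_{4\ell}(L_{j+1}\cup H_j). \]
Then \eqref{invariant} holds.

If $j<0$, let $U_j=F_{j+1}$. Then $\abs{U_j}\leq M_j$, and
$\partial U_j=\partial T-\partial E_{j+1}$ is supported in $L_{j+1}$. Apply
Lemma \ref{step} again, and define $F_j$ and $L_j$ as before, but now put
$E_j=E_{j+1}+U_j^\sharp$. Again \eqref{invariant} holds.

At the end $\abs{F_{-\Lambda}}\leq4^{-\Lambda}2^\Lambda<1$, so
$F_{-\Lambda}=0$ and $E=E_{-\Lambda}$ is a filling of $\partial T$. Let
$H=\bigcup_jH_j$. There were $2\Lambda$ steps, so (a) and (c) follow from
Lemma \ref{step}. Finally
$E=\sum_{j\geq0}2^jU_j^\sharp+\sum_{j<0}U_j^\sharp$, and hence
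\[ \abs E \ \leq \ \sum_{0\leq j<\Lambda}2^jM_j+\sum_{j<0}4^jM_0
\ \leq \ 3\Lambda bm. \qedhere \]
\end{proof}

We now combine this with coarsening. Let $z$ be a $k$-cycle of volume $x$.
Choose an integer $p\geq1$ such that
\begin{equation}\label{choosep}
p\,(Q-w-1) \ > \ Q+2w+k+6,
\end{equation}
which is possible by \eqref{threshold}, and set
\[ \Lambda=\lceil(\log x)^2\rceil, \qquad \ell=\Lambda^p, \qquad
s=8\Lambda\ell. \]
For a chain $T$ and a set of cells $W$, let $\cov(T,W)$ be the least number of
balls of radius $s$ that cover the support of $T\setminus W$.

\begin{proposition}\label{round}
There is a constant $q$ such that the following holds for all sufficiently
large $x$, with $\Gamma=\Lambda^q$. Let $T$ be a filling of $z$ with
$\abs T\leq2^{\Lambda/2}$, and let $W$ be a set of cells. Then $z$ has a
filling $T'$ with $\abs{T'}\leq\Gamma\abs T$ and
$\supp T'\subset N_\Gamma(\supp T)$, such that:
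\begin{itemize}
\item[(a)] if $W\supset\supp z$, then
$\cov(T',N_\Gamma(W))\leq\cov(T,W)/\Lambda$;
\item[(b)] if $W=\emptyset$, then
$\cov(T',\emptyset)\leq\cov(T,\emptyset)/\Lambda+\Gamma x$.
\end{itemize}
Moreover, $z$ has a filling $T''$ with $\abs{T''}\leq\Gamma\abs T$ and
$\supp T''\subset N_\Gamma(\supp T)$, which involves at most
$\Gamma(\cov(T,\emptyset)+x)$ cells.
\end{proposition}

\begin{proof}
By Lemma \ref{sparse} there is a $(4s,4s\Lambda,\Lambda+1)$-sparse map $\pi$
on the vertices of $T$. Let $\gamma$ be given by Lemma \ref{coarsen}. All the
tuples that occur have diameter at most $C\Lambda^2\ell$. By
\eqref{topsimplex} and the inequality $w\alpha<w+1$, they satisfy
\[ \abs{\iota\tau}\leq b, \qquad \abs{\partial\iota\tau}\leq b/\ell,
\qquad\text{where}\quad b=C(\Lambda^2\ell)^{w+1}. \]
Note that $b$, $\ell$, $s$, and the distance from $\tau$ to any cell of
$\iota\tau$, are all bounded by fixed powers of $\Lambda$. Also
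$x\leq\kappa\abs T$. So Lemma \ref{coarsen} shows that
$T''=\iota\pi_*PT-\iota\gamma$ has the stated properties, if $q$ is large.

Now put $\beta=\pi_*P(T\setminus W)$ and $\beta'=\pi_*P(T\cap W)$. Write
$\beta=\sum_{a=1}^nm_a\tau_a$ with distinct tuples $\tau_a$. Then
\[ \sum_a\abs{m_a} \ \leq \ \abs T, \qquad
n \ \leq \ (\Lambda+1)^{k+2}\cov(T,W). \]
For large $x$ we have $2b\abs T\leq2^\Lambda$. So Proposition \ref{removal}
applies to $\iota\beta=\sum m_a\,\iota\tau_a$, and gives a chain $E$ and a set
$H$. By \eqref{choosep}, for large $x$,
\[ \#H \ \leq \ C\Lambda^{Q+2w+k+5}\,\ell^{\,w+1-Q}\cov(T,W)
\ \leq \ \cov(T,W)/\Lambda. \]

Let $T'=E+\iota\beta'-\iota\gamma$. This is a filling of $z$. Its volume and
its distance from $T$ are bounded as claimed, by parts (b) and (c) of
Proposition \ref{removal}. Since
$\partial\iota\beta=z+\partial\iota\gamma-\partial\iota\beta'$, part (a) of
that proposition gives
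\[ \supp T' \ \subset \ N_s(H)\cup N_s(Z), \]
where $Z$ is the union of the supports of $z$, $\iota\gamma$, $\iota\beta'$
and their boundaries. If $W\supset\supp z$, then $N_s(Z)\subset N_\Gamma(W)$
for large $q$. If $W=\emptyset$, then $\beta'=0$ and $\#Z\leq\Gamma x$ for
large $q$. This proves (a) and (b).
\end{proof}

\subsection*{The bound}
It remains to iterate Proposition \ref{round}. Each application gains a factor
of $\Lambda$ in the covering number and loses a fixed power of $\Lambda$ in
volume, so the total loss is polynomial in $x$.

\begin{proof}[Proof of Theorem \ref{intthm}]
For bounded $x$ a least-volume filling will do, by Lemma \ref{density}(a). So
assume that $x$ is large. Let $T^0$ be a least-volume filling of $z$. Since
$\alpha<2$, we have $\abs{T^0}\leq x^2$.

Let $I$ be the least integer with $\Lambda^I>x^2$. Apply Proposition
\ref{round}(a) $I$ times, with $W=N_{i\Gamma}(\supp z)$ for $i=0,\dots,I-1$.
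The resulting filling $T^1$ satisfies
$\cov(T^1,N_{I\Gamma}(\supp z))<1$. Thus it lies within $I\Gamma$ of $z$. Its
volume is at most $\Lambda^{qI}x^2\leq x^{3q+2}$.

Let $J$ be the least integer with $\Lambda^J>x^{3q+2}$. Starting from $T^1$,
apply Proposition \ref{round}(b) $J$ times. The resulting filling $T^2$
satisfies $\cov(T^2,\emptyset)\leq1+2\Gamma x$. Finally, apply the last
assertion of the proposition to $T^2$.

Every filling in this process has volume at most
$\Gamma^{I+J+1}x^2\leq x^C$. This is less than $2^{\Lambda/2}$ for large $x$,
so each application of the proposition was legitimate. The final filling lies
within $(I+J+1)\Gamma$ of $z$, and involves at most $\Gamma(1+2\Gamma x+x)$
cells. Since $I,J\leq C\log x$ and $\Gamma\leq(\log x)^C$, the theorem
follows.
\end{proof}

\section{The lower bound}\label{lowersec}

To see that the threshold cannot be raised, we need groups for which
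$\FV^{(k)}_R(x)\simeq x^{1+1/w}$ and the conclusions of both theorems fail.
Let $G$ be a lattice in a Carnot group $\mathcal N$ of dimension $k+1$, and
let $e$ be its degree of polynomial growth. Give $\mathcal N$ a left-invariant
Riemannian metric in which the layers are orthogonal, and let $X$ be a
$G$-invariant smooth triangulation.

\subsection*{Top-dimensional fillings}
The complex $X$ is contractible and has dimension $k+1$, so every $k$-cycle
has a unique filling. Orient the $(k+1)$-cells coherently.

\begin{lemma}\label{topdim}
For every $R$ we have $\FV^{(k)}_R(x)\simeq x^{e/(e-1)}$. For each large $r$
there is a cycle of volume at most $Cr^{e-1}$ whose filling involves at least
$\epsilon r^e$ cells.
\end{lemma}

\begin{proof}
A ball of radius $r$ contains between $\epsilon r^e$ and $Cr^e$ cells of
dimension $k+1$. So for some integer $t\in[r,2r]$, at most $Cr^{e-1}$ of them
are at distance exactly $t$ from a given base cell. The sum of the
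$(k+1)$-cells in the ball of radius $t$ then has boundary of volume at most
$Cr^{e-1}$. This gives the second statement and the lower bound.

For the upper bound we use Varopoulos's inequality (see \cite{CSC}): a finite
set of $(k+1)$-cells with $y$ boundary faces has at most $Cy^{e/(e-1)}$
members. If $R$ is finite, apply this to the support of a filling $T$; each of
its boundary faces lies in $\supp\partial T$. If $R=\Z$, apply it to the sets
$\{T\geq i\}$ and $\{T\leq-i\}$ for $i\geq1$. Their numbers of boundary faces
add up to $\abs{\partial T}$.
\end{proof}

For $G=\Z^{k+1}$ we have $e=k+1$. The lower-dimensional exponents are
$\alpha_j=(j+1)/j$ \cite{FF}, and so $w=k=e-1$.

For the Heisenberg group of dimension $k+1=2m+1$ we have $e=k+2$. Young
\cite{Y1,Y2} showed that the integral exponents are $\alpha_j=(j+1)/j$ for
$j<m$, $\alpha_m=(m+2)/m$, and $\alpha_j=(j+2)/(j+1)$ for $j>m$. Their product
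over $j<k$ is $w=k+1=e-1$.

In both cases the exponent $e/(e-1)$ of Lemma \ref{topdim} equals $1+1/w$.

\subsection*{Simplices in Carnot groups}
For spanning systems, the same equality holds for every $G$ as above.

\begin{proposition}
The complex $X$ has a spanning system of exponent $e-1$.
\end{proposition}

\begin{proof}
For a tuple $\tau=(g_0,\dots,g_j)$ of points of $\mathcal N$, define a
Lipschitz simplex $\st\tau$ by coning $\st(g_1,\dots,g_j)$ to $g_0$ along the
paths $t\mapsto g_0\exp(t\xi)$. This gives a chain map that commutes with left
translations and with the Carnot dilations. A tuple of diameter at most
$r$, where $r\geq1$, is a translate of the $r$-dilate of a tuple in a fixed
compact set. The dilation multiplies $j$-dimensional volume by at most
$r^{e-1}$ when $j\leq k$. So $\st\tau$ has volume at most $Cr^{e-1}$ and
diameter at most $Cr$.

We use the Federer--Fleming deformation theorem in the following form
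\cite{FF}, \cite[Chapter 10]{ECHLPT}. A Lipschitz chain $A$ with simplicial
boundary differs from a simplicial chain by the boundary of a Lipschitz chain.
Both new chains lie within bounded distance of $A$, and have volume at most a
constant times that of $A$.

By induction on dimension, we choose simplicial chains $\iota\tau$ and
Lipschitz chains $h\tau$ with
\[ \partial h\tau \ = \ \st\tau-\iota\tau-h\partial\tau. \]
If $\tau=P\sigma$, take $\iota\tau=\sigma$ and choose $h\tau$ equivariantly,
using the contractibility of $\mathcal N$; there are finitely many orbits of
such tuples. Otherwise, apply the deformation theorem to
$\st\tau-h\partial\tau$, whose boundary is $\iota\partial\tau$. In either case
$\iota\tau$ and $h\tau$ have volume at most $Cr^{e-1}$ and lie within $Cr$ of
$\tau$.
\end{proof}

For example, if $G=\Z^k\rtimes\Z$ with monodromy a single unipotent Jordan
block, then the results of Section \ref{uppersec} are sharp with
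$w=k(k+1)/2$.

\section{Gaps in the spectra}

We finish by deducing the two corollaries.

\begin{proof}[Proof of Corollary \ref{jointcor}]
By Theorem \ref{finitethm}(a), for each $k\leq n$ either $\alpha_k=1$ or
$\alpha_k\geq1+1/(\alpha_1\cdots\alpha_{k-1})$. It remains to show that if
$k<n$ and $\alpha_k=1$, then $\alpha_{k+1}=1$. Take $X$ to be $n$-connected,
and suppose that $\FV^{(k)}_R(x)\leq C_0x$.

Let $z$ be a $(k+1)$-cycle of volume at most $x$, where $x\geq2$. Write
$z=\sum z_i$ as in Lemma \ref{cutting}, with $\Lambda=\lceil\log_2x\rceil$ and
$\ell=\lceil2\kappa C_0\Lambda\rceil$. Let $A_i$ be a least-volume filling of
$\partial z_i$. Then $\sum A_i$ is a cycle, and $\sum\abs{A_i}\leq x/2$. By
Lemma \ref{density}(b), each $A_i$ lies within $C\log x$ of $\partial z_i$. So
each cycle $y_i=z_i-A_i$ has diameter at most $C\log x$.

Lemma \ref{spanning} provides a spanning system through dimension $k+1$, which
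we extend to dimension $k+2$ as in \eqref{topsimplex}. Cone $Py_i$ to one of
its vertices and apply $\iota$. The result is a filling of $y_i$ of volume at
most $C(\log x)^C\abs{y_i}$. Since $z=\sum y_i+\sum A_i$, we obtain
\[ \FV^{(k+1)}_R(x) \ \leq \ \FV^{(k+1)}_R(x/2)+Cx(\log x)^C. \]
Hence $\FV^{(k+1)}_R(x)\preceq x(\log x)^C$, and $\alpha_{k+1}=1$.
\end{proof}

Recall from \cite{BBFS,BF} what it means for $\delta^{(k)}$ to have embedded
representatives. It requires a finite aspherical $(k+1)$-complex $K$ with
fundamental group $G$, a function $F\simeq\delta^{(k)}$, and embedded balls
$B_i\subset\widetilde K$. The boundary volumes $x_i$ of these balls tend to
infinity, and $B_i$ contains at least $F(x_i)$ cells of dimension $k+1$. (The
definition also limits how sparse the $x_i$ may be, but we do not need this.)

\begin{proof}[Proof of Corollary \ref{dehncor}]
Suppose that $1<\alpha_k<1+1/w$. By Lemma \ref{compare}, the hypotheses of
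Theorem \ref{intthm} hold. Let $X$ be the universal cover of a finite
simplicial complex homotopy equivalent to $K$. There are equivariant chain
maps $f\colon C_*(\widetilde K)\to C_*(X)$ and
$g\colon C_*(X)\to C_*(\widetilde K)$, and an equivariant chain homotopy $h$
with $\partial h+h\partial=\id-gf$. Each of these takes a cell to a chain of
bounded volume.

Let $z_i$ be the boundary of the fundamental chain of $B_i$. By Theorem
\ref{intthm}, the cycle $fz_i$ has a filling $T_i$ involving at most
$Cx_i(\log x_i)^C$ cells. Then $gT_i+hz_i$ is a filling of $z_i$, and it also
involves at most $Cx_i(\log x_i)^C$ cells. Fillings in $\widetilde K$ are
unique, so this chain is the fundamental chain of $B_i$. Hence, for large $i$,
\[ \epsilon x_i^{\alpha_k} \ \leq \ F(x_i) \ \leq \ Cx_i(\log x_i)^C, \]
which is impossible since $\alpha_k>1$.
\end{proof}

\end{document}
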